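\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\textbf{ON THE EXISTENCE AND PARTIAL REGULARITY OF MIN-MAX ANISOTROPIC MINIMAL SUBMANIFOLDS IN ARBITRARY CODIMENSION}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $F$ be a smooth elliptic integrand on the $k$-planes of a closed manifold, with $k\geq 3$ and arbitrary codimension. We prove that, after an arbitrarily small perturbation of $F$ in $C^m$, $2<m<k$, min-max produces a closed anisotropic minimal submanifold of multiplicity one which is regular away from a closed set of $k$-dimensional measure zero. Only Almgren's ellipticity is assumed; neither the atomic condition nor an Allard-type theorem is used. For $k=2$ we obtain a stationary rectifiable cycle of multiplicity one.
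\end{abstract}

\tableofcontents

\section{Introduction}

By \cite{DDL}, every closed manifold of dimension at least three contains a hypersurface, with small singular set, which is critical for a given elliptic surface energy. It is natural to ask for the same in higher codimension, with the regularity known there for minimisers: smoothness outside a closed null set \cite{Al68}. We answer this for a dense set of integrands (see Subsection \ref{notation} for definitions):

\begin{thm}\label{main}
Let $M$ be a closed smooth $n$-manifold, $3\leq k\leq n-1$, and $F$ a smooth elliptic integrand on its $k$-planes. Given a non-integer $m\in(2,k)$ and $\eps>0$, there are $h$ with $\|h\|_m<\eps$ and a non-zero rectifiable $k$-cycle $T$ modulo $2$ which is stationary for $F+h$. Away from a closed set of $\mathcal H^k$ measure zero, $\spt T$ is an embedded $C^{m+1}$ submanifold.
\end{thm}

Such cycles exist near every min-max level, and part of the conclusion also holds for surfaces:

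\begin{thm}\label{general}
Let $M$ and $F$ be as above, with $2\leq k\leq n-1$, and let $m\in(1,k)$ be a non-integer. Let $W$ be the width of a non-trivial homotopy class of families of $k$-cycles. For each $\eps>0$ there are $h$ with $\|h\|_m<\eps$ and a rectifiable cycle $T$ modulo $2$, stationary for $F+h$, with $|F(T)-W|<\eps$. If $m>2$ then $T$ has the regularity stated in Theorem \ref{main}.
\end{thm}

\begin{rem}
These are density statements, in a topology of finite order. We do not prove existence for $F$ itself, nor for perturbations small in $C^\infty$. When $k=2$ we prove rectifiability and multiplicity one, but not regularity.
\end{rem}

The closest earlier results are the following:
\begin{itemize}
\item For the area, Almgren \cite{Al65} found stationary integral varifolds in every codimension; see also \cite{Pi}. Their analysis rests on the monotonicity formula, which is special to the area \cite{All74}.
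\item The existence of anisotropic minimal hypersurfaces, conjectured in \cite{All83}, was established in \cite{DD} and \cite{DDL}. See \cite{DP,DHW,DH} for later developments and \cite{DR} for a survey. To our knowledge, anisotropic min-max theory has so far been confined to codimension one.
\item In higher codimension the theory of stationary varifolds needs further hypotheses on $F$. Allard's rectifiability theorem holds precisely under the atomic condition \cite{DDG}, and his regularity theorem is proved in \cite{DFT} under the stronger quadratic exposed condition. The case of a general elliptic integrand is discussed in \cite{DDKT}.
\end{itemize}

Since stationarity alone gives so little, we extract more from the min-max. The main technical result is that the critical varifold is approximated, at a definite rate, by cycles which are locally minimising:

\begin{thm}\label{technical}
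In the setting of Theorem \ref{general}, let $p$ be the dimension of the families. There is a varifold $V$ with $|F(V)-W|<\eps$, stationary for $F+h_0$ for some $h_0\in\B$, with the following property. For all sufficiently small $\rho>0$ and all disjoint open sets $U_1,\dots,U_J$ there is a cycle $T$ with
\[ d(T,V)\leq CJ\rho^k \]
which, for all but fewer than $3^p$ indices $i$, is $\rho$-minimal in $\{z: \operatorname{dist}(z,M\setminus U_i)>C\rho\}$. The constant $C$ and the threshold for $\rho$ do not depend on the sets $U_i$.
\end{thm}

\subsection{Notation}\label{notation}
\begin{itemize}
\item We embed $M$ in a Euclidean space. \emph{Cycles} are rectifiable $k$-cycles modulo $2$, and $\M$ denotes mass. We write $|T|$ and $\|T\|$ for the associated varifold and measure, and often write $T$ for $|T|$. Our reference for slicing, compactness and the deformation theorem is \cite{Fe}.

\item An \emph{integrand} is a positive function $F(z,S)$ on the bundle of unoriented $k$-planes, and $F(V)=\int F\,dV$. It is \emph{elliptic} if there is $c>0$ such that each frozen integrand $F_z=F(z,\cdot)$ satisfies
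\[ F_z(P+R)-F_z(P)\geq c\,\big(\M(P+R)-\M(P)\big) \]
for all $k$-planes $P$ and compactly supported cycles $R$ in $T_zM$; the differences are computed in a large ball. This is Almgren's uniform ellipticity with coefficients in $\mathbb Z_2$.

\item In a fixed finite atlas, $\|h\|_m=\max_{|\beta|\leq2}\|\partial_S^\beta h\|_{C^m}$, where $C^m$ is the H\"older space on the bundle. We set $F_h=F+h$ and $\B=\{\|h\|_m\leq\lambda\}$. Here $\lambda<\eps/2$ is so small that the $F_h$, $h\in2\B$, are uniformly positive and uniformly elliptic (Lemma \ref{basic}). The set $\B$ is convex and compact in $C^1$.

\item For varifolds $V,V'$ and $\kappa>0$ we set $d(V',V)=\sup_{h\in\B}|V'(h)-V(h)|$ and
\[ \Delta_\kappa(V',V)=\sup_{h\in\kappa\B}\big(F_h(V')-F_h(V)\big)=F(V')-F(V)+\kappa\, d(V',V). \]
The distance $d$ metrises varifold convergence under a mass bound. The quantity $\Delta_\kappa$ satisfies the triangle inequality, increases with $\kappa$, and obeys $|\Delta_\kappa(T',T)|\leq C\M(T+T')$ for $\kappa\leq2$.

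\item Let $Q$ be a coordinate ball or box of size $r$. After dilating $Q$ to unit size, let $d_Q(V',V)$ be the supremum of $|V'(g)-V(g)|$ over $g$ compactly supported in $Q$ with $\|g\|_m\leq1$. Adding test functions shows that, for sets $Q$ with bounded overlap,
\begin{equation}\label{sum}
\textstyle\sum_Q d_Q(V',V)\leq Cr^{-k-m}\,d(V',V).
\end{equation}

\item A cycle $T$ is \emph{$\rho$-minimal} in an open set $O$ if it is stationary in $O$ for some $F_h$, $h\in2\B$, and the following hold for every ball $B_r(z)\subset O$ with $r\leq\rho$:
\begin{itemize}
\item[(M1)] for each cycle $R$ supported in $B_r(z)$ there is $h\in2\B$ with $F_h(T+R)\geq F_h(T)$;
\item[(M2)] $\|T\|(B_r(z))\leq\Lambda r^k$, and $\|T\|(B_r(z))\geq r^k/\Lambda$ if $z\in\spt T$.
\end{itemize}
The constant $\Lambda$ is fixed in Lemma \ref{replace}.
\end{itemize}

\subsection{Almgren--Pitts min-max}\label{minmax}
A \emph{family} is a map $\Gamma$ from a compact polyhedron $\Sigma$ to the space of cycles which is continuous in the mass norm; homotopies are continuous in the same sense. The \emph{width} of a homotopy class is $W=\inf_\Gamma\max_{\Sigma}F\circ\Gamma$. Since $H_n(M;\mathbb Z_2)\neq0$, Almgren's isomorphism provides a non-trivial class with $\Sigma=S^{n-k}$; see \cite{Al62}, \cite[Chapter 4]{Pi} and \cite[Section 2]{LMN}. Families of small mass are null-homotopic by Lemma \ref{interp} below, so $W>0$ for every non-trivial class. We may assume that $\eps<W$.

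We use Almgren's extension theorem \cite{Al62} in the form given in \cite[Section 2, Approximation results]{LMN}. For each $j$ there are $C_0,\delta_0>0$ as follows. Let cycles be assigned to the vertices of a subcomplex of a regular subdivision of $[0,1]^j$, with adjacent values differing by mass at most $\delta<\delta_0$. Then the assignment extends to a family with oscillation at most $C_0\delta$ on each cell, whose restriction to a cell depends only on the values at the vertices of that cell. (The standing homological assumption of \cite{LMN} serves to define widths and is not needed for this statement.)

\subsection{Strategy}
\begin{enumerate}
\item \textbf{Lowering families.} If a varifold is stationary for no $F_h$, $h\in\B$, then a flow lowers the energy in proportion to the distance travelled. An energy drop obtained in this way can pay for a local modification whose cost is small compared with that distance. An induction on the number of parameters turns this into Theorem \ref{technical}.

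\item \textbf{Rectifiability.} A modification at scale $\rho$ costs $\rho^k$, while $d$ resolves the scale $\rho$ with a loss of $\rho^{-m}$. As $m<k$, the cycles of Theorem \ref{technical} at consecutive scales agree in most balls. Hence they converge to $V$ without cancellation.

\item \textbf{Regularity.} Where $V$ is close to a smooth solution, the approximating cycle is itself a smooth graph in some shell. Testing with this graph improves the excess of $V$ in the shell, and a radial variation carries the improvement to the interior. This can fail in only finitely many boxes.
\end{enumerate}

\subsection{Structure and remarks}
Section \ref{plane} collects estimates for cycles near a plane. Sections \ref{deform} and \ref{local} treat deformations of families and local replacements. Section \ref{decay} proves the decay of the excess, and Section \ref{proofs} contains the proofs of the theorems.

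\begin{rem}
Several techniques are borrowed. Paying for a local modification with an energy drop secured beforehand was used, for one-parameter families of hypersurfaces, in \cite{CLS} and \cite{BM}. Comparing energy drop with distance is in the spirit of \cite{DM}. Lemma \ref{colours} is a version of the combinatorial argument of \cite{Pi}. Lemma \ref{compare}(c) adapts the identity of Knops and Stuart \cite{KS}, and the small-scale part of Lemma \ref{graph} follows the scheme of \cite{Al68,Ev}.
\end{rem}

\section{Cycles close to a plane}\label{plane}

We write $z=(x,y)\in\R^k\times\R^{n-k}$, let $D_r$ be the disc of radius $r$ in $\R^k$, and set $Q_r=D_r\times\{|y|<r\}$. Let $\K$ be the class of integrands $\Phi$ on $Q_1$ with a fixed ellipticity constant, a fixed positive lower bound and a fixed bound on $\|\Phi\|_m$. These constants will be relaxed finitely many times. When $m>2$, let $\K(\eta)\subset\K$ consist of those $\Phi$ for which the first and second $z$-derivatives of $\partial_S^\beta\Phi$, $|\beta|\leq2$, are bounded by $\eta$. Dilating a coordinate box of size $r$ to $Q_1$ turns each $F_h$, $h\in 2\B$, into an element of $\K(Cr)$.

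We denote by $f(x,y,A)$ the non-parametric integrand of $\Phi$, so that a graph has energy $\int f(x,w,\nabla w)\,dx$. A \emph{solution} is a function whose graph is $\Phi$-stationary.

\subsection{Height and excess}
Let $O\subset\R^k$ be open and connected, and let $T$ be a cycle in $O\times\R^{n-k}$ on whose support $y$ is bounded. By the constancy theorem $T$ projects to $O$ or to $0$, and we call it \emph{odd} or \emph{even} accordingly.

Suppose $T$ is odd. A point of $T$ is \emph{simple} if it is alone in its fibre and its tangent plane is the graph of a matrix $A$ with $|A|\leq1$. Let $G\subset O$ be the projection of the simple points. For a function $\gamma$ with $|\nabla\gamma|\leq\frac12$, define the shear $\sigma_\gamma(x,y)=(x,y-\gamma(x))$ and the \emph{excess}
\[ e_\gamma(O')=\|\sigma_{\gamma\#}T\|(O'\times\R^{n-k})-|O'|. \]
By the area formula $e_\gamma$ is a non-negative measure, and
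\begin{equation}\label{excess}
e_\gamma(O')\ \text{ is comparable to }\ \int_{G\cap O'}|A-\nabla\gamma|^2\,dx+\big(\text{mass of the non-simple points over }O'\big).
\end{equation}
In particular $|O'\setminus G|\leq Ce_\gamma(O')$. After applying the shear we write $e$, $y$, $A$ for $e_\gamma$, $y-\gamma$, $A-\nabla\gamma$.

\begin{lem}\label{height}
There is a function $u\in BV(O;\R^{n-k})$, the \emph{height} of $T$, with $u=y$ on $G$ and $Du=A1_G\,dx+\nu$, where $|\nu|\leq Ce$. Each component $u_i$ lies between the bounds of $y_i$ on $\spt T$. If $O'\subset O$ is a disc, cube or annulus of fixed shape and diameter $r$, and $\bar u$ is the mean of $u$ over it, then
\begin{equation}\label{poincare}
\int_{O'}\min\{|u-\bar u|^2,r^2\}\,dx\leq Cr^2e(O').
\end{equation}
\end{lem}
\begin{proof}
The image of $T$ under $(x,y)\mapsto(x,y_i)$ has codimension one. It therefore bounds a set $\Omega$ of finite perimeter, which we choose to contain the points with $y_i\ll0$. Put $u_i(x)=\int(1_\Omega(x,t)-1_{t<0})\,dt$. Then $Du_i$ is the projection of the horizontal part of $D1_\Omega$. The simple points contribute the $i$th row of $A1_G\,dx$, and the other points contribute at most their mass.

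Next, $|u-\bar u|\leq C(I(|A|1_G)+I|\nu|)$, where $I$ is the Riesz potential of order one on $O'$. This operator has norm at most $Cr$ on $L^2$, and also from measures to $L^1$. As $\min\{(s+t)^2,r^2\}\leq2s^2+2rt$, we obtain \eqref{poincare}.
\end{proof}

\begin{lem}\label{basic}
\begin{enumerate}
\item[(i)] For $g=g(S)$ we have $|g(P+R)-g(P)|\leq C\|g\|_{C^2}(\M(P+R)-\M(P))$. Thus ellipticity is preserved by changes of coordinates and by $C^2$-small perturbations.
\item[(ii)] Let $\Phi$ be elliptic, $T_i\to T$ in the flat topology, and $|T_i|\to V$. Then, on each Borel set, $\Phi(V)-\Phi(T)\geq c(\|V\|-\|T\|)\geq0$. If $\|V\|=\|T\|$ then $V=|T|$.
\item[(iii)] There is $a\in(0,1)$ as follows. If $V$ is stationary for some $\Phi\in\K$ in a small ball $B_r$, then $\|V\|(B_s)\leq C(s/r)^a\|V\|(B_r)$ for $s\leq r$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The cycle $P+R$ is odd over $P$ and its height has compact support, so $\int_GA=-\nu(P)$. Expand the non-parametric form of $g$ to first order in $A$ and use \eqref{excess}.

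(ii) Non-negative continuous integrands which satisfy the ellipticity inequality with $c=0$ are lower semicontinuous; see \cite[5.1.5]{Fe}, whose proof is unchanged modulo $2$. Apply this to $\zeta(z)(\Phi-c)$ and $\zeta(z)$ for $\zeta\geq0$. For the last claim apply it to $1\pm tg(z,S)$ with $g$ smooth and $t$ small, as (i) permits.

(iii) Test with $\varphi(z)z$, where $\varphi$ cuts off between $B_{r/2}$ and $B_r$. Dilation multiplies a frozen energy by a $k$th power, so
\[ \|V\|(B_{r/2})\leq C\|V\|(B_r\setminus B_{r/2})+Cr\|V\|(B_r). \]
For small $r$ this gives $\|V\|(B_{r/2})\leq\theta\|V\|(B_r)$ with $\theta<1$. Now iterate.
\end{proof}

\begin{lem}\label{cut}
Let $T$ be a cycle in $Q_1$, let $0<s'<s''\leq1$ and $s<s''$. Suppose that the mass $\beta$ of $T$ in $D_{s''}\times\{s'<|y|<s''\}$ is sufficiently small. Then there is a cycle in $D_s\times\R^{n-k}$, supported in $\{|y|<s''\}$, which equals $T$ on $\{|y|\leq s'\}$ and has mass at most $C\beta$ elsewhere. The constants depend on $s,s',s''$.
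\end{lem}
\begin{proof}
Slice $T$ along a level of $|y|$ near the middle of the layer, and restrict the slice to a disc of radius between $s$ and $s''$. We can arrange that the resulting chain and its boundary have mass at most $C\beta$. Apply the deformation theorem on a fixed fine grid. The polyhedral part vanishes when $\beta$ is small, so over $D_s$ the slice bounds a chain of mass at most $C\beta$ inside the layer. Add this chain to the part of $T$ below the slice.
\end{proof}

\subsection{Comparison and radial variation}
Let $T$ be odd over a disc. Let $\varphi(x)\in[0,1]$ be a cutoff function which equals $1$ on a disc $D$ and vanishes outside $D\cup\A$, where $\A$ is an adjacent annulus. Let $\Phi_0\in\K$ be independent of $z$, with non-parametric form $f_0$, and let $q=Df_0(0)$. Set
\[ e^*=e(\A)+\int|y|^2|\nabla\varphi|^2\,d\|T\|,\qquad
\D=\int\varphi\,\Phi_0\,d|T|-f_0(0)\int\varphi\,dx+\int_Gq:(u\otimes\nabla\varphi)\,dx. \]
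Let $X=\varphi(x)\,(x,y)$, and write $\delta_\Phi T(X)$ for the first variation.

\begin{lem}\label{compare}
\begin{enumerate}
\item[(a)] $c\,e(D)\leq\D+Ce^*$.
\item[(b)] The image $T'$ of $T$ under $(x,(1-\varphi)y)$ satisfies $\Phi_0(T')-\Phi_0(T)\leq-\D+Ce^*$.
\item[(c)] If $|z||\nabla\varphi|\leq C$ on $\spt T$, then $\delta_{\Phi_0}T(X)=k\D+O(e^*)$.
\item[(d)] Let $m>2$ and $\Phi\in\K(\eta)$, and suppose that $0$ is a solution for $\Phi$ and that $\Phi_0=\Phi(0,\cdot)$. Then
\[ |\delta_\Phi T(X)-\delta_{\Phi_0}T(X)|\leq C_\varphi\,\eta\Big(e(D\cup\A)+\int|y|^2d\|T\|\Big). \]
\end{enumerate}
\end{lem}
\begin{proof}
Let $T''$ be the image of $T$ under $(x,\varphi y)$. It equals $T$ over $D$. As $T$ is odd, it equals the plane $P=\{y=0\}$ outside $D\cup\A$. At simple points over $\A$ with $|y||\nabla\varphi|\leq1$,
\[ f_0(\varphi A+y\otimes\nabla\varphi)=\varphi f_0(A)+(1-\varphi)f_0(0)+q:(y\otimes\nabla\varphi)+O(|A|^2+|y|^2|\nabla\varphi|^2). \]
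The differential of the map is a rank one perturbation of a contraction, so its Jacobians are at most $C(1+|y||\nabla\varphi|)$. The remaining points over $\A$ thus contribute $O(e^*)$. Hence $\Phi_0(T'')-\Phi_0(P)\leq\D+Ce^*$, and ellipticity gives (a). The same computation with $1-\varphi$ in place of $\varphi$ gives (b).

Over $G$, the first variation along $X$ of a non-parametric integrand $\psi$ has density
\begin{equation}\label{density}
\psi\,(k\varphi+x\cdot\nabla\varphi)+\varphi\,(x\cdot\psi_x+y\cdot\psi_y)+\psi_A:\big((y-Ax)\otimes\nabla\varphi\big).
\end{equation}
Over $D$ the field $X$ is a dilation, so there the first variation of $\Phi_0$ is exactly $k\Phi_0$, at non-simple points too. Expanding \eqref{density} over $\A$ and using Lemma \ref{height}, we obtain
\[ \delta_{\Phi_0}T(X)=k\!\int\!\varphi\,\Phi_0\,d|T|+f_0(0)\!\int\! x\cdot\nabla\varphi+\int q:\big(Du\,(x\cdot\nabla\varphi)+(u-Du\,x)\otimes\nabla\varphi\big)+O(e^*). \]
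Integrating by parts, the last two integrals equal $-k\int\varphi$ and $k\int q:(u\otimes\nabla\varphi)$. This proves (c).

For (d), let $\psi=f-f_0$, $b(x)=\psi_A(x,0,0)$ and $c(x)=\psi_y(x,0,0)$. Since $0$ is a solution for both $f$ and $f_0$, we have $\operatorname{div}b=c$. Non-simple points contribute $O(\eta e)$. We split $\psi=\psi^0+\psi^1+\psi^2$, with
\[ \psi^0=b:A+c\cdot y,\qquad \psi^1=\psi(x,y,0)-c\cdot y, \]
and treat the three terms in turn.
\begin{itemize}
\item $\psi^0$ is a null Lagrangian, and \eqref{density} is linear in $(y,A)$ for it, with continuous coefficients. So its integral along $(u,Du)$ vanishes, by approximation with smooth functions. Replacing $Du$ by $A1_G$ costs $O(\eta e)$.
\item For $\psi^1$, the expression \eqref{density} is $\operatorname{div}_x(\psi^1\varphi x)+\varphi\,y\cdot\psi^1_y$, and $|\psi^1_y|\leq C\eta|y|$. By the chain rule in $BV$, the first term integrates to $-\int_G\varphi\,\psi^1_y\cdot Ax+O(\eta e)$. Both terms are thus $O(\eta(\int|u|^2+e))$.
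\item For $\psi^2$ we have $|\psi^2|+|\psi^2_x|\leq C\eta|A|(|y|+|A|)$, $|\psi^2_y|\leq C\eta|A|$ and $|\psi^2_A|\leq C\eta(|y|+|A|)$. So \eqref{density} is $O(\eta(|y|^2+|A|^2))$.\qedhere
\end{itemize}
\end{proof}

\subsection{Smooth solutions}
Let $m>2$. Ellipticity implies the Legendre--Hadamard condition for $f_{AA}$. We use two standard consequences of the $L^p$ and Schauder theories for systems close to a constant coefficient one (see \cite{GM}).
\begin{itemize}
\item[(S1)] For small $\eta$, a solution for $\Phi\in\K(\eta)$ with sufficiently small Lipschitz constant is $C^{m+1}$, with uniform interior estimates.
\item[(S2)] Let $\gamma_i$ be solutions on $D_1$ for $\Phi_i\in\K(\eta_i)$, with $\eta_i\to0$ and $\sup|\nabla\gamma_i|\to0$. Let $v$ solve the limiting linearised system on $D_1$, and let $t_i\to0$. Then there are solutions $\gamma_i'$ on $D_{7/8}$ with $\|\gamma_i'-\gamma_i-t_iv\|_{C^2}=o(t_i)$. Likewise, as $\eta\to0$, an affine function of small slope is approximated in $C^2$ by solutions.
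\end{itemize}
The second is the implicit function theorem for the Dirichlet problem in a H\"older space.

\section{Deformation of families}\label{deform}

\subsection{Interpolation}
A map into the cycles is \emph{$\beta$-continuous} if every point has a neighbourhood on which the oscillation in mass is at most $\beta$.

\begin{lem}\label{interp}
Let $\Gamma$ be a family on $\Sigma$, with $\dim\Sigma\leq p$, and let $\beta>0$ be small.
\begin{enumerate}
\item[(i)] If $\Psi$ is $\beta$-continuous on $\Sigma\times[0,1]$ and $\Psi(\cdot,0)=\Gamma$, then there is a homotopy $\Psi'$ starting at $\Gamma$ with $\M(\Psi+\Psi')\leq C_p\beta$.
\item[(ii)] If $\phi_s$ is the flow of a smooth field compactly supported in an open set $U$, then there is such a $\Psi$ with $\Delta_2(\Psi(t,s),\phi_{s\#}\Gamma(t))\leq\beta$. If $\Sigma$ is a point, $\Psi$ may be taken piecewise constant, with jumps supported in $U$, and ending at $\phi_{1\#}\Gamma$.
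\end{enumerate}
\end{lem}
\begin{proof}
(i) We first show that a family $\Gamma_0$ on $\partial[0,1]^j$ with mass at most $\beta$ contracts to $0$ through cycles of mass at most $C\beta$. Subdivide finely, and consider the product of this complex with a single edge. Apply the extension theorem with the values of $\Gamma_0$ at the bottom vertices and $0$ at the top ones. We obtain a homotopy of mass at most $C\beta$ from some $\Gamma_0'$ to $0$, and $\M(\Gamma_0+\Gamma_0')\leq\beta/2$ if the subdivision is fine enough. Repeat with $\Gamma_0+\Gamma_0'$, and so on. The sum of these homotopies converges uniformly and contracts $\Gamma_0$.

Now triangulate $\Sigma\times[0,1]$ finely. Let $\Psi'=\Psi$ at the vertices and on $\Sigma\times\{0\}$, and extend one skeleton at a time.

(ii) Let $\beta'\ll\beta$, and replace each $\Gamma(t)$ by a nearby element $T$ of a finite $\beta'$-net of $\Gamma(\Sigma)$. Using unions of small balls with generic radii, choose open sets $\emptyset=E_0\subset\dots\subset E_l=M$ such that, for every $T$ in the net, $\|T\|(E_{j+1}\setminus E_j)\leq\beta'$ and $\partial(T\llcorner E_j)$ has finite mass. For consecutive points $s<s'$ of a partition of $[0,1]$, pass through the cycles
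\[ \phi_{s'\#}(T\llcorner E_j)+\phi_{s\#}(T\llcorner(M\setminus E_j))+\phi_\#\big([s,s']\times\partial(T\llcorner E_j)\big),\qquad j=0,\dots,l. \]
These depend linearly on $T$, and the mass of the last term tends to zero with the mesh. For a fine partition all the required properties follow.
\end{proof}

\subsection{Avoidable varifolds}
Fix $p$ and set $L=2^{p+4}$.

\begin{definition}
A varifold $V$ is \emph{avoidable} if there are arbitrarily small $t>0$ with the following property. Let $\Gamma$ be any family on a finite union of cubes of a grid in $\R^j$, $j\leq p$, with $d(\Gamma,V)\leq Lt$. Then there is a homotopy $\Gamma_s$ of $\Gamma$ such that, at every point,
\[ \Delta_1(\Gamma_s,\Gamma)\leq t\ \text{ for all } s,\qquad \Delta_1(\Gamma_1,\Gamma)\leq-2t. \]
\end{definition}

\begin{prop}\label{unavoidable}
If $W$ is the width of a class of $p$-dimensional families, then some varifold $V$ with $|F(V)-W|<\eps$ is not avoidable.
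\end{prop}
\begin{proof}
Suppose not. Let $I=(W-\eps,W+\eps)$ and $\kappa_j=2^{-j-1}$. We prove the following for $j\leq p$ by induction, the case $j=-1$ being empty.
\begin{itemize}
\item[$(\mathrm P_j)$] Let $w<w_2$ lie in $I$ and let $\delta>0$. Every family $\Gamma$ of dimension at most $j$ with $F\circ\Gamma\leq w_2$ has a homotopy with $\Delta_{\kappa_j}(\Gamma_s,\Gamma)\leq\delta$ and $F\circ\Gamma_1\leq w$.
\end{itemize}
For $j=p$ this contradicts the definition of $W$.

Assume $(\mathrm P_{j-1})$ and choose $w_0<w_1<w$ in $I$. Cover the compact set $\{w_1\leq F\leq w_2\}$ of varifolds by finitely many balls $\{d(\cdot,V_i)<t_i\}$. Here $t_i$ is as in the definition for $V_i$, and $t_i<\min\{\delta/2,(w_1-w_0)/7\}$. Let $t_*=\min t_i$ and let $\delta'\ll t_*$. We construct a homotopy with
\begin{equation}\label{step}
\Delta_{\kappa_j}(\Gamma_s,\Gamma)\leq\tfrac\delta2+2\delta',\quad \Delta_{\kappa_j}(\Gamma_1,\Gamma)\leq2\delta',\quad F\circ\Gamma_1\leq\max\{F\circ\Gamma-\tfrac{t_*}2,\ w_1+3\delta'\}.
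\end{equation}
Repeating this a number of times independent of $\delta'$, and taking $\delta'$ small, gives $(\mathrm P_j)$.

Triangulate so finely that $\Delta_1\leq\delta'$ between any two values of $\Gamma$ on a simplex. Apply $(\mathrm P_{j-1})$ on the $(j-1)$-skeleton, with target level $w_0$ and error $\delta'$. Extend the homotopy over each $j$-simplex $\sigma$ by retracting $\sigma\times[0,1]$ onto its bottom and sides. Along the extended homotopy we have $\Delta_{\kappa_{j-1}}(\cdot,\Gamma)\leq2\delta'$. Let $\Psi$ be its final family, and let $H=F\circ\Gamma-F\circ\Psi$ be the drop, so that
\begin{equation}\label{drop}
\kappa_{j-1}\,d(\Psi,\Gamma)\leq H+2\delta'.
\end{equation}
If $F\circ\Gamma<w_1$ at the barycentre of $\sigma$, then \eqref{step} already holds on $\sigma$.

Otherwise the value of $\Gamma$ at the barycentre is within $t=t_i$ of some $V_i$. On $\partial\sigma$ we have $H>6t$. On $\{H<6t\}$ we have $d(\Psi,V_i)\leq Lt$, by \eqref{drop}. Identify the interior of $\sigma$ with $\R^j$, and choose a finite union of cubes in $\{H<6t\}$ whose interior contains $\{H\leq5t\}$. Run the homotopy given by the avoidability of $V_i$ there, for a time which is continuous, equal to $1$ on $\{H\leq4t\}$ and equal to $0$ on $\{H\geq5t\}$. Call the result $\Gamma_1$.

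Where $H\leq4t$ we get $\Delta_{\kappa_j}(\Gamma_1,\Gamma)\leq-2t+2\delta'$. Where $H\geq4t$, \eqref{drop} gives $\Delta_{\kappa_j}(\Psi,\Gamma)\leq-H/2+\delta'$, so $\Delta_{\kappa_j}(\Gamma_1,\Gamma)\leq-t+\delta'$. Thus \eqref{step} holds on $\sigma$. The boundary of $\sigma$ was not moved in this last stage, so the simplices can be treated independently.
\end{proof}

\section{Local replacements}\label{local}

\subsection{Properties of unavoidable varifolds}

\begin{lem}\label{stationary}
If $V$ is not avoidable, then it is stationary for $F_{h}$ for some $h\in\B$.
\end{lem}
\begin{proof}
Otherwise the compact convex set of distributions $\{\delta_{F_h}V:h\in\B\}$ does not contain $0$. By the Hahn--Banach theorem there is a smooth field $X$ with $\delta_{F_h}V(X)\leq-2$ for all $h\in\B$. Since $\B$ is compact in $C^1$, the flow of $X$ satisfies $\Delta_1(\phi_{s\#}V',V')\leq-s$ for all $V'$ near $V$ and all small $s\geq0$. Flowing for time $3t$ and applying Lemma \ref{interp} shows that $V$ is avoidable.
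\end{proof}

Given constants $K$ and $\tau$, an open set $U$ is \emph{$\tau$-reducible} for $T$ if there are cycles $T=T_0,\dots,T_l$ such that
\[ \spt(T_{i+1}+T_i)\subset U,\quad\M(T_{i+1}+T_i)\leq\tau,\quad\Delta_1(T_i,T)\leq\tau,\quad\Delta_1(T_l,T)\leq-K\tau. \]

\begin{lem}\label{colours}
For a suitable $K$, let $V$ not be avoidable and let $\tau$ be sufficiently small. Given disjoint open sets $U_1,\dots,U_J$, there is a cycle $T$ with $d(T,V)\leq C\tau$ for which fewer than $3^p$ of these sets are $\tau$-reducible.
\end{lem}
\begin{proof}
Let $t=C_1\tau$ and $K=4C_1$, with $C_1$ large. For small $\tau$ there is a family $\Gamma$ within $Lt$ of $V$ which admits no homotopy as in the definition. Suppose that each of its members has at least $3^p$ reducible sets among the $U_i$.

Subdivide the cubes of the domain finely. A vertex shares a cube with fewer than $3^p$ other vertices. So we can assign to each vertex $v$ a set which is reducible for $\Gamma(v)$, in such a way that distinct vertices of a cube receive distinct sets. Let $\Gamma(v)+R_v(s)$, $s\in[0,1]$, run through the corresponding sequence, as a step function with $R_v(0)=0$.

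Choose continuous functions $\chi_v\in[0,1]$, compactly supported in the open stars of the vertices, with $\max_v\chi_v=1$. Put
\[ \Psi(\cdot,s)=\Gamma+\textstyle\sum_vR_v(s\chi_v). \]
Near each point at most $2^p$ terms are non-zero, and their supports are disjoint, so their effects on each $F_h$ add. If the subdivision is fine, $\Psi$ is therefore $C\tau$-continuous, and
\[ \Delta_1(\Psi(\cdot,s),\Gamma)\leq C\tau,\qquad\Delta_1(\Psi(\cdot,1),\Gamma)\leq(C-K)\tau, \]
with $C=C(p)$. For large $C_1$, Lemma \ref{interp}(i) yields a homotopy as in the definition, a contradiction.
\end{proof}

\subsection{Construction of the replacement}

\begin{lem}\label{replace}
There are constants $c,C,\Lambda$ as follows. Suppose that $\tau$ is small and $U$ is not $\tau$-reducible for $T$, and let $\rho=c\tau^{1/k}$. Then there is a cycle $T^*$, equal to $T$ outside $U$, with $d(T^*,T)\leq C\tau$, which is $\rho$-minimal in $\{\operatorname{dist}(\cdot,M\setminus U)>C\rho\}$.
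\end{lem}
\begin{proof}
\textit{Step 1: a maximal descent.} Consider two kinds of moves from a cycle $T'$:
\begin{itemize}
\item adding a cycle $R$ supported in $U$, with $\M(R)\leq\tau$ and $\Delta_2(T'+R,T')\leq0$;
\item following a flow supported in $U$, along which $\Delta_2(\phi_{s\#}T',T')\leq0$.
\end{itemize}
Let $T'$ be obtained from $T$ by finitely many moves. Then $\Delta_2(T',T)\leq0$. By Lemma \ref{interp}(ii) and irreducibility,
\[ -K\tau<\Delta_1(T',T)\leq-d(T',T). \]
Choose $T_{i+1}$, obtainable from $T_i$, with energy within $1/i$ of the infimum over such cycles, starting with $T_1=T$. No move from $T_{i+1}$ then lowers $F$ by more than $1/i$. Along a subsequence, $|T_i|\to V^*$ and $T_i+T_\infty=\partial Y_i$ for a cycle $T_\infty$, where $\M(Y_i)\to0$. We have $d(V^*,T)\leq K\tau$.

The separation argument of Lemma \ref{stationary} shows that $V^*$ is stationary in $U$ for some $F_h$, $h\in2\B$. Indeed, otherwise one flow would lower all late $T_i$ by a fixed amount. By Lemma \ref{basic}(iii), $\|V^*\|$ has no atoms in $U$.

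\textit{Step 2: minimality.} Let $B\Subset U$ be a ball and $R$ a cycle supported in $B$, with $\|V^*\|(\overline B)+\M(R)\leq\tau/4$. For a generic slightly larger ball $B'$, the slices of $Y_i$ by $\partial B'$ have mass tending to zero along a subsequence. Put $T_i'=T_i+\partial(Y_i\llcorner B')+R$. Then $\M(T_i'+T_i)\leq\tau$ for large $i$, so maximality gives $\liminf\Delta_2(T_i',T_i)\geq0$. Hence, for some $h\in2\B$,
\[ F_h\big((T_\infty+R)\llcorner B'\big)\geq F_h(V^*\llcorner B'). \]
Taking $R=0$ and using Lemma \ref{basic}(ii), we get $V^*=|T_\infty|$ in $U$. For general $R$ we then get the inequality in (M1) for $T_\infty$.

\textit{Step 3: density bounds.} Let $\mu=\|T_\infty\|$, and let $B_{2r}\Subset U$ have $\mu(B_{2r})\leq c_1\tau$, with $c_1$ small. Choose a sphere between $B_r$ and $B_{2r}$ on which the slice of $T_\infty$ has mass at most $C\mu(B_{2r})/r$. Deform this slice onto a grid of size $\delta r$ in a chart, and fill the result in the $k$-skeleton. Since the coefficients are in $\mathbb Z_2$, the latter filling has mass at most $C_\delta r^k$. Retract onto the ball. If the total filling has mass larger than a fixed multiple of $\mu(B_r)$, the next inequality is trivial; otherwise Step 2 applies. In both cases
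\[ \mu(B_r)\leq C\delta\,\mu(B_{2r})+C_\delta r^k. \]
Let $N$ be the supremum of $\mu(B_s(z))$ over balls with $B_{2s}(z)\subset B_{2r}$. Covering such a ball by boundedly many balls of radius $s/4$ gives $N\leq C\delta N+C_\delta r^k$. Fixing $\delta$ small, we conclude that
\begin{equation}\label{upper}
\mu(B_{2r})\leq c_1\tau\quad\Longrightarrow\quad\mu(B_r)\leq Cr^k.
\end{equation}
As $\mu$ has no atoms, the hypothesis holds for some $r>0$ at all centres in a given compact subset of $U$. By \eqref{upper} and a covering, it passes from $r$ to $2r$ as long as $r\leq2\rho$, provided $c$ is small. Each such step shrinks the set of centres by $Cr$, for a total of $C\rho$. This proves the upper bound in (M2).

It follows that (M1) holds for all $R$, since competitors of large mass have larger energy. Comparison with isoperimetric fillings gives $\mu(B_r)\leq C(\frac{d}{dr}\mu(B_r))^{k/(k-1)}$, and hence the lower bound in (M2).

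Finally let $T^*=T_i+\partial(Y_i\llcorner U')$, with $i$ large. Here $U'\Subset U$ is a generic open set containing the points at distance at least $\rho$ from $M\setminus U$. These cycles equal $T_\infty$ in $U'$ and converge to $V^*$ along a subsequence.
\end{proof}

\begin{rem}\label{compact}
Let $T_i$ be $\rho_i$-minimal in balls of radius $r_i\leq\rho_i$, with $r_i\to0$, and dilate these balls to unit size. By (M2), a subsequence converges in the flat topology to a cycle $T$. Patching in $T$ as in Step 2, and using (M1) and Lemma \ref{basic}(ii), we see that also $|T_i|\to|T|$ in the open ball.
\end{rem}

\section{Decay of the excess}\label{decay}

In this section $m>2$, so that $k\geq3$. We work in a box dilated to $Q_1$, with $\rho$ measured in the dilated coordinates.

\subsection{A criterion for graphicality}

\begin{lem}\label{graph}
After decreasing $a$, for each $\delta>0$ there is $\eps_1>0$ as follows. Let $T$ be odd over $D_s$ and $\rho$-minimal in the $s$-neighbourhood of its support, where $\rho\leq s$. Let $\ell$ be affine with $|\nabla\ell|\leq\frac1{10}$, and suppose that
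\[ e_\ell(D_s)+s^{k+1}\leq\eps_1\rho^{k-a}s^a. \]
Then for all sufficiently small $r$, the part of $\spt T$ over $D_r$ lies within $\delta r$ of an affine graph whose slope is within $\delta$ of $\nabla\ell$.
\end{lem}
\begin{proof}
Set $\Theta(r)=\min\{r^k,\rho^{k-a}r^a\}$.

\textit{Step 1: a height bound.} Let $\delta'\in(0,1]$, and suppose that $e(D_{2r})\leq\eps'\Theta(r)$, the excess being taken with respect to an affine function. We claim that $|y-\bar u|\leq\delta'r$ on $\spt T$ over $D_r$, if $\eps'$ is small in terms of $\delta'$.

By \eqref{poincare}, the mass of $T$ over $D_{2r}$ at which $|y-\bar u|>\delta'r/2$ is at most $C_{\delta'}\eps'\Theta(r)$. A point violating the claim is thus the centre of a ball of radius $\delta'r/4$ with at most this mass. If $r\leq\rho$ this contradicts (M2). If $r>\rho$, then by Lemma \ref{basic}(iii) the concentric ball of radius $\delta'\rho/4$ has mass at most $C_{\delta'}\eps'\rho^k$, again contradicting (M2).

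\textit{Step 2: scales above $\rho$.} Suppose Step 1 applies at scale $r$ with $\delta'=1$. Translate so that $u$ has mean zero on $\A=D_r\setminus D_{r/2}$. Then $e^*\leq Ce(\A)$ by \eqref{poincare}. If $\Phi_0$ is the frozen form of the integrand for which $T$ is stationary, then $|\delta_{\Phi_0}T(X)|\leq Cr^{k+1}$. Lemma \ref{compare}(a) and (c) give $e(D_{r/2})\leq Ce(\A)+Cr^{k+1}$. Hence, for some $\theta<1$,
\[ e(D_{r/2})\leq\theta\,e(D_r)+Cr^{k+1}. \]
Take $a$ with $\theta<2^{-a}$. By induction $e(D_r)\leq C\eps_1\Theta(r)$ for $\rho\leq r\leq s$; this bound keeps Step 1 applicable throughout.

\textit{Step 3: scales below $\rho$.} Let $r\leq c\rho$, and suppose that Step 1 applies at scale $r$. Apply (M1) to the competitor in Lemma \ref{compare}(b), and then use (a). For $r/2\leq r_1<r_2\leq r$ we get
\[ e(D_{r_1})\leq Ce(D_{r_2}\setminus D_{r_1})+\frac{C}{(r_2-r_1)^{2}}\int_{D_r\times\R^{n-k}}|y|^2d\|T\|+Cr^{k+1}. \]
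Filling the hole and iterating over the radii in the usual way yields
\begin{equation}\label{cacc}
e(D_{r/2})\leq Cr^{-2}\int_{D_r\times\R^{n-k}}|y|^2d\|T\|+Cr^{k+1}.
\end{equation}

Let $E=r^{-k}e_\ell(D_r)+r^{1/2}$. We claim that there is $\vartheta\leq\frac1{16}$ such that, if $E$ is small, some affine $\ell'$ satisfies
\[ |\nabla\ell'-\nabla\ell|\leq C\sqrt E,\qquad(\vartheta r)^{-k}e_{\ell'}(D_{\vartheta r})\leq E/4. \]
Consider a sequence with $E\to0$, dilated so that the discs have unit radius, with $\bar u=0$. The $z$-derivatives of the integrands are then $O(E^2)$. As $|Du|(D_1)\leq C\sqrt E$, a subsequence of $u/\sqrt E$ converges in $L^1$ to some $v$, and $A1_G/\sqrt E\rightharpoonup\nabla v$ in $L^2$.

Testing stationarity with vertical fields $\zeta(x)$ gives $\int_Gf_{AA}(0)(A,\nabla\zeta)=O(E)$. So $v$ solves a constant coefficient Legendre--Hadamard system, and $\int|\nabla v|^2\leq C$. By Step 1, $\sup|y|\to0$ over $D_{1/2}$. Therefore the non-simple points contribute $o(E)$ to $\int|y|^2d\|T\|$ there. For the same reason, \eqref{poincare} on small cubes shows that $u/\sqrt E\to v$ in $L^2$ over $D_{1/4}$.

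Let $\ell'$ be $\ell$ plus $\sqrt E$ times the affine Taylor polynomial of $v$. The integral of $|y-\ell'|^2$ over the part of $T$ above $D_{2\vartheta}$ is at most $(C\vartheta^{k+4}+o(1))E$. Now \eqref{cacc}, applied with respect to $\ell'$, gives the claim for small $\vartheta$.

By Step 2, and since $s\leq\eps_1$, the quantity $E$ is small at $r=c\rho$. Iterating the claim, $E$ decays geometrically and the changes of slope have small sum. Step 1 then completes the proof.
\end{proof}

\subsection{Improvement of the excess}
Let $|\gamma|\leq\frac1{100}$ on $D_1$. We say that a cycle $T_0$ is \emph{$E$-close to $\gamma$} in $Q_1$ if there is an odd cycle $\tilde T$ over $D_1$, supported in $\{|y|\leq1\}$, with
\[ \|T_0+\tilde T\|(Q_1)+e_\gamma(D_1)+\int|y-\gamma|^2d\|\tilde T\|\leq E, \]
where the excess is that of $\tilde T$. We say that $T_0$ is \emph{$E$-close to $\emptyset$} if $\|T_0\|(Q_1)\leq E$. Divide $Q_{3/4}\setminus Q_{1/2}$ into $3^p$ disjoint open \emph{shells} $Q_{s_{i+1}}\setminus\overline{Q_{s_i}}$ of equal width, and set
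\[ \alpha=\frac{a}{k(k+2)}. \]

\begin{prop}\label{improve}
For each $\eps_2>0$ there is $\eps_0>0$ as follows. Let $E\leq\eps_0$ and $\rho^k=E^{1+\alpha}$, and suppose that all the integrands $F_h$ belong to $\K(\eps_0)$. Let $T_0$ be a cycle which is stationary for one of them, $\Phi$. Let $T$ be a cycle which is $\rho$-minimal in the middle half of one of the shells, with $d_{Q_1}(T,T_0)\leq\eps_0E$.
\begin{enumerate}
\item[(i)] If $T_0$ is $E$-close to $\emptyset$, then $\|T_0\|(Q_{1/2})\leq\eps_2E$.
\item[(ii)] Suppose that $T_0$ is $E$-close to a solution $\gamma$ with $|\nabla\gamma|\leq\eps_0$. Then there are a solution $\gamma'$ on $D_{1/2}$ with $|\nabla\gamma'-\nabla\gamma|\leq C\sqrt E$, and an odd cycle $T_1$ over $D_{1/2}$, equal to $T_0$ in $Q_{1/2}$, such that
\[ e_{\gamma'}(D_{1/2})+\int|y-\gamma'|^2d\|T_1\|\leq\eps_2E. \]
\end{enumerate}
The constant $C$ does not depend on $\eps_2$.
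\end{prop}
\begin{proof}
We consider a sequence with $\eps_0\to0$ and prove the conclusions, along a subsequence, with $o(E)$ in place of $\eps_2E$. We may assume that the shell is the same throughout. We shrink it finitely many times, by fixed amounts, without further comment.

\textit{Step 1: the empty part.} In case (ii), consider the points of the shell at a fixed positive distance from the graph of $\gamma$. In case (i), consider all points of the shell. Each is the centre of a ball of fixed radius in which $T_0$, and hence $T$, has mass at most $CE$. By Lemma \ref{basic}(iii), the concentric ball of radius $\rho$ has $T$-mass at most $CE\rho^a=o(\rho^k)$. By (M2), $T$ vanishes at these points. Consequently $T_0$ has mass $o(E)$ there.

In case (i), test the stationarity of $T_0$ with $\varphi(z)z$, where $\varphi$ cuts off within the shell. As in Lemma \ref{basic}(iii) we get $\|T_0\|(Q_{1/2})=o(E)$. From now on we are in case (ii).

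\textit{Step 2: $T$ is a graph.} By Step 1, the part of $T$ in the shell is a cycle over an annulus $\A$, supported near the graph of $\gamma$. Testing its closeness to $T_0$ shows that $\int|y-\gamma|^2d\|T\|\leq CE$ there, and that its mass is bounded above and below.

Suppose that this cycle is even. The vertical homotopy onto the graph of $\gamma$ gives $T=\partial Y$ over $\A$, with $\M(Y)\leq C\sqrt E$. Apply (M1) to $\partial(Y\llcorner B)$, for a suitable ball $B$ between $B_{\rho/2}(z)$ and $B_\rho(z)$. This gives $\|T\|(B_{\rho/2}(z))\leq C\|Y\|(B_\rho(z))/\rho$. Summing, the mass of $T$ over a smaller annulus is at most $C\sqrt E/\rho$. This tends to zero because $k\geq3$ and $\alpha<\frac12$, a contradiction. So the cycle is odd.

Let $J_\gamma(z,S)$ be the Jacobian of $\sigma_\gamma$ along $S$. By (S1), cutoffs of $J_\gamma$ are bounded in $\|\cdot\|_m$. Using them as test functions, we find that $T$ has excess $e_\gamma(\A)\leq CE$.

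Let $x_0\in\A$, let $\ell$ be tangent to $\gamma$ at $x_0$, and define $s$ by $s^{k+1}=\rho^k$. By \eqref{excess},
\[ e_\ell(D_s(x_0))+s^{k+1}\leq CE\leq C\rho^{k-\frac a{k+2}}=o\big(\rho^{k-\frac a{k+1}}\big)=o(\rho^{k-a}s^a). \]
By Lemma \ref{graph}, $T$ is the graph over $\A$ of a function $w$ whose local Lipschitz constant tends to zero. By (S1), $w$ is bounded in $C^{m+1}$. Moreover $\|w-\gamma\|_{W^{1,2}}\leq C\sqrt E$.

\textit{Step 3: $T_0$ is close to $w$.} By Step 1, $T_0$ has mass $o(E)$ in the top part of the shell. Apply Lemma \ref{cut} there. We obtain a cycle $T_1$ in a cylinder, which agrees with $T_0$ below that part and differs from it by mass $o(E)$ within that part. It differs from $\tilde T$ by mass at most $CE$, so it is odd.

Now use the test function $\zeta(x)\chi(y)(J_w+|y-w|^2)$, where $\zeta$ is supported in $\A$ and $\chi$ cuts off in the top part of the shell. Its integral over $T$ is exactly $\int\zeta\,dx$. Hence, for $T_1$,
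\begin{equation}\label{closew}
e_w(\A)+\int_{\A\times\R^{n-k}}|y-w|^2d\|T_1\|=o(E).
\end{equation}

\textit{Step 4: a new solution.} Shear by $\gamma$. The resulting integrands lie in $\K(o(1))$, since $\nabla\gamma\to0$ locally in $C^2$ by (S1) and interpolation. Let $u$ be the height of $\tilde T$. Along a subsequence, $u/\sqrt E$ converges in $L^1$ to some $v$ with $\|v\|_{W^{1,2}}\leq C$.

Test the stationarity of $T_0$ with vertical fields and subtract the equation for $\gamma$. This gives $\int_Gf_{AA}(0)(A,\nabla\zeta)=o(\sqrt E)$, so $v$ solves the limiting linearised system. By (S2) there is a solution $\gamma'=\gamma+\sqrt E\,v+o(\sqrt E)$.

Let $g=w-\gamma'$ on $\A$. Then $\|g\|_{W^{1,2}}\leq C\sqrt E$, and $\|g\|_{L^1}=o(\sqrt E)$ by \eqref{closew}. So $\|g\|_{L^2}=o(\sqrt E)$ by Rellich's theorem.

In the original coordinates, test the stationarity of $T_0$ with the vertical field $\zeta^2g\,\chi$. By \eqref{closew}, we may replace $T_0$ by the graph of $w$ at a cost of $o(E)$. Subtracting the equation for $\gamma'$, we obtain
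\[ \int\big(f_A[w]-f_A[\gamma']\big):\nabla(\zeta^2g)+\big(f_y[w]-f_y[\gamma']\big)\cdot\zeta^2g=o(E), \]
where $[w]$ denotes evaluation at $(x,w,\nabla w)$. The slopes tend to zero, so G\aa rding's inequality gives $\int\zeta^2|\nabla g|^2=o(E)$. Thus \eqref{closew} also holds with $\gamma'$ in place of $w$.

\textit{Step 5: the interior.} Shear by $\gamma'$, and apply Lemma \ref{compare} to $T_1$ with $\nabla\varphi$ supported in $\A$. By Step 4, $e^*=o(E)$. The total excess and the integral of the squared height are $O(E)$. Since $T_0$ is stationary and has mass $o(E)$ where $\chi$ varies, $\delta_\Phi T_1(X)=o(E)$. Parts (d), (c) and (a) of the lemma now give, in turn,
\[ \delta_{\Phi_0}T_1(X)=o(E),\qquad\D=o(E),\qquad e(D)=o(E). \]
Finally, \eqref{poincare} on $D\cup\A$, together with the height bound over $\A$, gives $\int|y-\gamma'|^2d\|T_1\|=o(E)$ over $D\cup\A$.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{general} \& \ref{technical}}\label{proofs}

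\subsection{Proof of Theorem \ref{technical}}
Let $V$ be given by Proposition \ref{unavoidable}. It is stationary for some $F_{h_0}$, $h_0\in\B$, by Lemma \ref{stationary}. Given $\rho$, let $\tau=(\rho/c)^k$ and take the cycle provided by Lemma \ref{colours}. Apply Lemma \ref{replace} in each $U_i$ which is not $\tau$-reducible. The modifications have disjoint supports, so they can be made simultaneously, and each moves the cycle by at most $C\tau$ in the distance $d$. \qed

\subsection{Proof of Theorem \ref{general}: rectifiability}
Let $V$ be as in Theorem \ref{technical}. We show that $V=|T_0|$ for a cycle $T_0$. Set $\theta=(k-m)/(2n)$ and $\rho_i=2^{-i}$, and take a cubical grid of side $\rho_i^\theta$ in the ambient Euclidean space. By averaging over translations, we can arrange that the $C\rho_i$-neighbourhood of its walls has $\|V\|$-measure at most $C\rho_i^{1-\theta}$. By Lemma \ref{basic}(iii), the $C\rho_i$-neighbourhood of each cube has measure at most $C\rho_i^{a\theta}$.

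At most $C\rho_i^{-n\theta}$ cubes meet $M$. Applying Theorem \ref{technical} to them gives cycles $T_i$ with
\[ \rho_i^{-m}\,d(T_i,V)\leq C\rho_i^{(k-m)/2}. \]

\textit{Step 1: consecutive cycles agree in most balls.} Let $r=r_i=\rho_{i+1}/100$, and cover $M$ by balls $B$ of radius $r$ with $r/2$-separated centres. Fix a small $\mu>0$. Call $B$ \emph{regular} if $T_i$ and $T_{i+1}$ are both $100r$-minimal in $100B$ and $d_{10B}(T_i,T_{i+1})\leq r^\mu$.

Balls failing the first condition lie near the walls, or near one of fewer than $2\cdot3^p$ cubes. Testing with a cutoff function at scale $r$ shows that $T_i$ and $T_{i+1}$ have mass at most $Cr^\mu$ in their union. By \eqref{sum}, at most $Cr^{-k+(k-m)/2-\mu}$ further balls fail the second condition, and each has mass at most $Cr^k$. So, for small $\mu$, the irregular balls carry mass at most $Cr^\mu$.

A cycle modulo $2$ is determined by its varifold. By Remark \ref{compact} and a contradiction argument, there are therefore $\delta_i\to0$ such that, for every regular $B$, the cycle $T_i+T_{i+1}$ is in $4B$ the boundary of a chain of mass at most $\delta_ir^{k+1}$.

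\textit{Step 2: a global estimate.} By (M2), at most $Cr^{-k}$ regular balls have $4B$ meeting the supports. Split them into a bounded number of classes, in each of which the balls $4B$ are disjoint. For each class in turn, and each ball in it, add to the current cycle the boundary of a small local filling, restricted to a suitable ball between $2B$ and $3B$. This removes the cycle there and leaves a slice of mass at most $C\delta_ir^k$. It also preserves the existence of small local fillings, up to a constant factor.

We obtain $T_i+T_{i+1}=Z+\partial Y$ with $\M(Y)\leq C\delta_ir$. The cycle $Z$ consists of pieces of these slices and of a part, of mass at most $Cr^\mu$, in the irregular balls. Deform $Z$ onto a grid of size $r$. A face of the grid can appear only if $Z$ has mass at least $cr^k$ in the neighbouring cubes. For large $i$ the slices cannot supply half of this, so at most $Cr^{\mu-k}$ faces appear. Hence
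\[ T_i+T_{i+1}=P_i+\partial Y_i,\qquad\M(P_i)\leq Cr_i^\mu,\qquad\M(Y_i)=o(r_i). \]
Summing, $T_i$ converges in the flat topology to a cycle $T_0$, and
\[ T_i+T_0=P_i'+\partial Y_i',\qquad\M(P_i')+\M(Y_i')/r_i\to0. \]

\textit{Step 3: no mass is lost.} Take a partition of unity $\zeta_B$, subordinate to the balls $2B$, with $|\nabla\zeta_B|\leq C/r$. Given $\delta>0$, Remark \ref{compact} and the lower semicontinuity of mass provide $\delta'>0$ such that, for large $i$,
\[ \|T_i\|(\zeta_B)\leq\|T_0\|(\zeta_B)+\delta r^k \]
whenever $B$ is regular and $(\|P_i'\|+\|Y_i'\|/r)(4B)\leq\delta'r^k$. The remaining balls carry $T_i$-mass $o(1)$.

Summing over the balls $2B$ which meet $\spt T_i$ gives $\|V\|(M)\leq\M(T_0)+C\delta$. As $\delta$ is arbitrary, Lemma \ref{basic}(ii) shows that $V=|T_0|$. \qed

\subsection{Proof of Theorem \ref{general}: regularity}
Let $m>2$. Fix $\vartheta=10^{-4}$ and $q>\max\{n,m/\alpha\}$. Let $\eps_2$ be small in terms of $\vartheta$ and $q$, and let $\eps_0$ be given by Proposition \ref{improve}. We may decrease $\eps_0$ so that it is well below the thresholds in (S1). Set
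\[ E_j=\vartheta^{qj}E_0,\qquad r_j=\vartheta^jr_0,\qquad \omega_j=\tfrac{\eps_0}2+C\textstyle\sum_{i<j}\sqrt{E_i}, \]
with $C$ as in that proposition. We fix $E_0$ so small that $\omega_j\leq\eps_0$ for all $j$, and let $r_0$ be any sufficiently small radius.

Fix a coordinate chart. Call a point $z$ \emph{$j$-good} if one of the following holds, after dilation to $Q_1$:
\begin{itemize}
\item in the box of size $r_j$ about $z$, $T_0$ is $E_j$-close to a solution $\gamma$ with $|\gamma(0)|\leq\frac1{200}$ and $|\nabla\gamma|\leq\omega_j$ (\emph{graph type});
\item in the box of size $r_j/1000$ about $z$, $T_0$ is $E_j$-close to $\emptyset$ (\emph{empty type}).
\end{itemize}

\textit{Step 1: few boxes fail.} If $z$ is $j$-good and the conclusion of Proposition \ref{improve} holds in its box, then $z$ is $(j+1)$-good. This is clear for the empty type. For the graph type there are two cases. If $|\gamma'(0)|\leq\vartheta/200$, apply Lemma \ref{cut} to $T_1$ at scale $\vartheta$. Otherwise $Q_{\vartheta/1000}$ is at a definite distance from the graph of $\gamma'$, so it has mass at most $C\eps_2E_j$.

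Say that $z$ \emph{fails at step $j$} if it is $j$-good but not $(j+1)$-good. For each of the two types, choose a maximal disjoint collection of boxes about such points, and let $n_j$ be its cardinality. Let $U_i$ be the union of the $i$th shells of these boxes, $1\leq i\leq3^p$. Apply Theorem \ref{technical}, with $\rho$ equal to a constant multiple of $r_jE_j^{(1+\alpha)/k}$.

We obtain a cycle $T$ with $d(T,T_0)\leq Cr_j^kE_j^{1+\alpha}$ which, for one value of $i$, has the minimality required by Proposition \ref{improve} in the $i$th shell of every box. Since the boxes fail, $d_Q(T,T_0)>\eps_0E_j$ in each box $Q$. By \eqref{sum},
\[ n_j\leq Cr_j^{-m}E_j^\alpha\leq Cr_0^{-m}\vartheta^{(q\alpha-m)j}. \]
In particular no point fails at step $j$ when $j$ is large. All failing points therefore lie in finitely many closed balls, whose radii $\varrho$ satisfy
\begin{equation}\label{failing}
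\textstyle\sum\varrho^k\leq Cr_0^{k-m}.
\end{equation}

\textit{Step 2: regularity where nothing fails.} Suppose that every point near $z_0$ is $j$-good for all $j$, and fix $\kappa>0$. We claim that if $j$ is large, and a ball of radius $\kappa r_j$ near $z_0$ has mass at most $C_\kappa E_jr_j^k$, then the concentric ball of half the radius has no mass.

Indeed, a box of graph type and size $r$ has mass at least $cr^k$. So, a fixed number of steps later, all points of the smaller ball are of empty type. By induction they remain so at every later step $i$. The mass of the smaller ball is then at most $Cr_i^{-n}E_i$, which tends to zero.

It follows that each $z\in\spt T_0$ near $z_0$ is of graph type for all large $j$. Moreover, within distance $r_j/2$ of $z$, the support lies within $C\kappa r_j$ of the corresponding graph. Apply this to two nearby points of the support, at the scale of their distance, with $\kappa\ll\vartheta$. We find that near $z_0$ the support lies in a graph with small Lipschitz constant. By the constancy theorem, $T_0$ is locally either zero or this graph. In the latter case the graph is $C^{m+1}$ by (S1).

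\textit{Step 3: conclusion.} At $\mathcal H^k$-almost every $z\in M$, either $\|T_0\|$ has density zero, or $T_0$ agrees with a $C^1$ submanifold through $z$ up to a chain of density zero at $z$. In the second case choose, from a fixed countable collection of charts, one in which the tangent plane has slope less than $\eps_0/4$. By Lemma \ref{cut} and (S2), in both cases all points of a neighbourhood of $z$ are $0$-good, for every sufficiently small $r_0$.

Fix a chart and $\bar r>0$, and consider the points for which this holds for all $r_0<\bar r$. By Step 2, those at which $\spt T_0$ is singular lie in the balls of \eqref{failing}, for every such $r_0$. As $m<k$, they form an $\mathcal H^k$-null set. Taking a countable union, the singular set of $\spt T_0$, which is closed, has $\mathcal H^k$ measure zero. \qed

\subsection{Proof of Theorem \ref{main}}
Apply Theorem \ref{general} to the non-trivial class of Subsection \ref{minmax}, with $\eps<W$. The resulting cycle has positive energy, so it is not zero. \qed

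\end{document}
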